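\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cU{\mathcal U}

\title{Blowups, finite generation, and rational normal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the blowup of $\PP^n$, $n\geq3$, at $k$ points in linearly general position is a Mori dream space, for every $k$ larger than an absolute constant. This happens exactly when the points lie on a rational normal curve, or when $k=n+4$ and projection from one of the points takes the others to a rational normal curve. The result is a converse to a theorem of Castravet and Tevelev, up to one new family of Mori dream spaces, and it decides Hilbert's fourteenth problem for the corresponding Nagata actions. The proof combines Gale duality, wall-crossing for sheaves on rational surfaces, and the relative Manin--Mumford theorem.
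\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first counterexamples to Hilbert's fourteenth problem came from blowups of projective spaces. Let a linear subspace $G\subset\CC^k$ act on $\CC[x_1,\dots,x_k,y_1,\dots,y_k]$ by
\begin{equation}\label{nagata}
x_i\mapsto x_i,\qquad y_i\mapsto y_i+g_ix_i\qquad(g\in G).
\end{equation}
The standard basis of $\CC^k$ defines $k$ points of $\PP^n=\PP(\CC^k/G)$. Suppose that they are distinct and that $n\geq2$, and let $X$ be the blowup of $\PP^n$ at these points. Then the ring of invariants is the Cox ring
$$\Cox(X)=\bigoplus_{L\in\Pic(X)}H^0(X,L)$$
(\cite{Nag59}, \cite{Muk01}). It is finitely generated if and only if $X$ is a \emph{Mori dream space} in the sense of Hu and Keel \cite{HK00}.

For very general points, the work of Mukai \cite{Muk01}, \cite{Muk05} and of Castravet and Tevelev \cite{CT06} shows that $X$ is a Mori dream space if and only if $k\leq n+3$, or $(n,k)$ is $(3,7)$ or $(4,8)$, or $n=2$ and $k\leq8$. In the remaining cases, Cremona transformations produce infinitely many exceptional divisors. For $k=n+4$, the birational geometry of $X$ is studied in \cite{ACKM26}.

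Special points can behave quite differently. Castravet and Tevelev proved that $X$ is a Mori dream space whenever the points lie on a rational normal curve, however many there are \cite[Theorem 1.2]{CT06}. Other finitely generated examples appear in \cite{SX10} and \cite{TVV11}, while Totaro found special configurations for which finite generation fails \cite{Tot08}. The argument with Cremona transformations does not extend to special points, because they may fall into degenerate position after a few steps.

\begin{notn}
A \emph{configuration} in $\PP^n$ is an ordered set $P$ of $k\geq n+3$ points in linearly general position. We write $X_P$ for the blowup of $\PP^n$ at $P$, $H$ for the pullback of the hyperplane class, and $E_i$ for the exceptional divisor over $P_i$. We say that the effective cone $\Eff(X_P)$ is \emph{polyhedral} if it is generated by the classes of finitely many effective divisors.
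\end{notn}

\begin{question}\label{question}
For which configurations $P$ is $X_P$ a Mori dream space? Do rational normal curves account for all the examples with many points?
\end{question}

We answer Question~\ref{question} as soon as $k$ exceeds a constant that does not depend on the dimension.

\begin{theorem}\label{main}
There is an integer $k_0$ with the following property. Let $n\geq3$, and let $P$ be a configuration of $k\geq\max\{k_0,n+4\}$ points in $\PP^n$. Then the following are equivalent.
\begin{enumerate}
\item $X_P$ is a Mori dream space.
\item $\Eff(X_P)$ is polyhedral.
\item Either $P$ lies on a rational normal curve, or $k=n+4$ and projection from some point of $P$ maps the other points to a rational normal curve in $\PP^{n-1}$.
\end{enumerate}
\end{theorem}

The second alternative in (3) gives Mori dream spaces in every dimension.

\begin{theorem}\label{family}
Let $P$ be a configuration of $n+4$ points in $\PP^n$, $n\geq3$. If projection from one of the points maps the others to a rational normal curve, then $X_P$ is a Mori dream space.
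\end{theorem}

To restate Theorem~\ref{main} in terms of invariants, recall that a \emph{generalized Reed--Solomon code} of dimension $g$ is a subspace of the form $\{(c_1p(t_1),\dots,c_kp(t_k)) : p\in\CC[t],\ \deg p<g\}$, with the $t_i$ distinct and the $c_i$ nonzero.

\begin{corollary}\label{hilbert}
Let $k\geq k_0$, and let $G\subset\CC^k$ be a subspace of dimension $g$, $3\leq g\leq k-4$, whose Pl\"ucker coordinates are all nonzero. If $g\geq4$, the ring of invariants of \eqref{nagata} is finitely generated if and only if $G$ is a generalized Reed--Solomon code. If $g=3$, it is finitely generated if and only if $G$ becomes such a code after one coordinate is forgotten.
\end{corollary}

Some lower bound on $k$ is needed, as eight general points in $\PP^4$ show. Our proof does not give a numerical value for $k_0$, and we do not classify the examples with fewer points.

The proof of Theorem~\ref{main} goes through surfaces. When $k-n$ is large, one reaches a large planar configuration by projecting from points of $P$. When $k-n$ is small, and in particular for $k=n+4$, too few points survive the projection. We then use \emph{Gale duality}, which attaches to $n+4$ points of $\PP^n$ a set of $n+4$ points of $\PP^2$. Mukai \cite{Muk05} had the idea of viewing $X_P$ as a moduli space of rank $2$ bundles on the blowup of $\PP^2$ at the dual points. This was carried out for general points in \cite{CCF19} and \cite{ACKM26}. We use it, for arbitrary configurations, to attach an exceptional divisor on $X_P$ to each ruling of the dual surface. Here a \emph{ruling} is the class of a fiber of a morphism to $\PP^1$ with general fiber $\PP^1$.

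\begin{theorem}\label{rulings}
Let $P$ be a configuration of $n+4$ points in $\PP^n$, $n\geq5$, and let $S$ be the blowup of $\PP^2$ at the Gale dual points. If $\Eff(X_P)$ is polyhedral, then $S$ has only finitely many rulings.
\end{theorem}

It remains to study planar configurations whose blowup has finitely many rulings. Whenever nine of the points lie on a smooth cubic, their differences must be torsion. The relative Manin--Mumford theorem shows that these conditions are overdetermined unless many of the points lie on one curve of degree at most three. A lattice argument then leaves only conics.

The paper is arranged as follows. Section~\ref{sec:gale} collects what we need about projections and Gale duality. In Section~\ref{sec:moduli}, we prove Theorem~\ref{rulings}. In Section~\ref{sec:plane}, we study blowups of the plane with finitely many rulings. Section~\ref{sec:cone} contains the proof of Theorem~\ref{family}, and Section~\ref{sec:proof} those of Theorem~\ref{main} and Corollary~\ref{hilbert}.

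The base field is $\CC$.

\section{Configurations and Gale duality}\label{sec:gale}

This section introduces two operations that make a configuration smaller, and recalls that Gale duality interchanges them.

\subsection{Deletion and projection}
Let $P$ be a configuration of $k$ points in $\PP^n$. Projection from $P_k$ gives a configuration of $k-1$ points in $\PP^{n-1}$. If $k\geq n+4$, deleting $P_k$ gives a configuration of $k-1$ points in $\PP^n$.

\begin{lemma}\label{minors}
Let $n\geq3$, and let $P'$ be obtained from $P$ by a deletion or a projection. If $\Eff(X_P)$ is polyhedral, then so is $\Eff(X_{P'})$. If $X_P$ is a Mori dream space, then so is $X_{P'}$.
\end{lemma}

\begin{proof}
Embed $\Pic(X_{P'})$ in $\Pic(X_P)$ as the subgroup of classes $dH-\sum m_iE_i$ with $m_k=0$ in the case of deletion, and with $m_k=d$ in the case of projection. Both embeddings preserve spaces of sections, since a hypersurface of degree $d$ with a point of multiplicity $d$ is a cone. Hence $\Eff(X_{P'})$ is a rational linear section of $\Eff(X_P)$, and $\Cox(X_{P'})$ is the ring of invariants of a torus acting on $\Cox(X_P)$.
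\end{proof}

\subsection{Gale duality}
Write $k=n+s+2$. Lifting the points of $P$ to vectors, we get a surjection $\CC^k\to\CC^{n+1}$ whose kernel $G$ has dimension $s+1$. The coordinates of $\CC^k$ restrict to $k$ linear forms on $G$. The corresponding points $Q_1,\dots,Q_k\in\PP^s$ form the \emph{Gale dual} $Q$ of $P$, which is well defined up to projective equivalence. The following facts are classical, the last one being due to Goppa; see \cite[Chapter III]{DO88} and \cite{EP00}.

\begin{proposition}\label{gale}
\begin{enumerate}
\item $Q$ is in linearly general position, and its Gale dual is $P$.
\item Deleting $P_i$ from $P$ is Gale dual to projecting $Q$ from $Q_i$.
\item If the $P_i$ are the points with parameters $t_i\in\PP^1$ on a rational normal curve in $\PP^n$, then the $Q_i$ are the points with the same parameters on a rational normal curve in $\PP^s$.
\end{enumerate}
\end{proposition}

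In particular, for $k=n+4$, condition (3) of Theorem~\ref{main} says that all but at most one of the points of $Q\subset\PP^2$ lie on a conic.

\section{Rulings and moduli spaces of sheaves}\label{sec:moduli}

In this section we prove Theorem~\ref{rulings}. We fix a configuration $P$ of $k=n+4\geq9$ points in $\PP^n$ and put $X=X_P$. We denote by $S$ the blowup of $\PP^2$ at the Gale dual points, by $h,e_1,\dots,e_k$ the usual basis of $\Pic(S)$, and by $K$ the canonical class of $S$.

\subsection{Walls and chambers}
Let $\cU$ be the convex cone of ample real classes $L$ on $S$ with $K\cdot L<0$. A \emph{wall} is a hyperplane $(2D+K)^\perp$ that meets $\cU$, where $D\in\Pic(S)$ and $D\cdot(D+K)\geq-2$. The walls are locally finite in $\cU$, and the components of their complement are the \emph{chambers}. For $L$ in a chamber, let $M_L$ be the moduli space of $L$-slope-stable torsion-free sheaves of rank $2$ with $c_1=-K$ and $c_2=2$.

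The next statement rests on \cite{EG95}. In this form it is proved in \cite[Section 3]{ACKM26}, for the blowup of $\PP^2$ at arbitrary distinct points.

\begin{theorem}\label{walls}
\begin{enumerate}
\item $M_L$ depends only on the chamber of $L$. It is either empty or a smooth projective variety of dimension $n$. It carries a universal family, and all its points are vector bundles.
\item If $D$ defines a wall, then $D\cdot(D+K)=-2$ and $-n\leq D^2\leq1$.
\item Let $M_+$ and $M_-$ correspond to adjacent chambers on the positive and negative sides of the wall $(2D+K)^\perp$. The bundles in $M_+$ but not in $M_-$ are the nonsplit extensions
$$0\to\cO(-K-D)\to F\to\cO(D)\to0,$$
and they form a subvariety $\PP\Ext^1(\cO(D),\cO(-K-D))\cong\PP^{n-1+D^2}$. The bundles in $M_-$ but not in $M_+$ form a $\PP^{-D^2}$. If $D^2=1$, then $M_+=\PP^n$ and $M_-=\emptyset$. If $D^2=0$, then $M_+$ is the blowup of $M_-$ at a point.
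\end{enumerate}
\end{theorem}

The classes $D$ and $-K-D$ define the same wall, and their squares add up to $1-n$. Thus $M_+$ and $M_-$ are isomorphic in codimension one, unless the wall can be defined by a class with $D^2\in\{0,1\}$.

\subsection{The blowup as a moduli space}
The following lemma is proved in \cite{ACKM26} for Cremona-general points. We check that linearly general position is enough.

\begin{lemma}\label{XisM}
The class $L=(k-3)h-\sum e_i$ lies in a chamber, and $M_L\cong X$.
\end{lemma}

\begin{proof}
Put $L_x=xh-\sum e_i$. The class $L_{\lceil k/2\rceil}$ is represented by a union of strict transforms of lines, each through at most two of the points, so it is nef. It follows that $L_x\in\cU$ for $x\geq k-3$.

Suppose that such an $L_x$ lies on a wall, and write $\pm(2D+K)=-ah+\sum b_ie_i$ with $a>0$. The integers $a$ and $b_i$ are odd. Since $(2D+K)^2=1-k$, we have
$$\sum b_i^2=a^2+k-1,\qquad \sum b_i=ax.$$
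If $a\geq3$, the Cauchy--Schwarz inequality gives $x^2\leq k(k+8)/9<(k-3)^2$, which is false. So $a=1$ and $b_i=\pm1$. The only walls met are therefore $D=h$, at $x=k$, and $D=h-e_i$, at $x=k-2$.

For $k-2<x<k$, the moduli space is $\PP\Ext^1(\cO(h),\cO(-K-h))=\PP H^1(h-\sum e_i)$. By \cite[Proposition 2.5]{ACKM26}, which assumes only linearly general position, it can be identified with $\PP^n$ in such a way that the bundle corresponding to $P_i$ contains $\cO(h-e_i)$. This bundle is destabilized at the wall $D=h-e_i$. Crossing these $k$ walls one at a time thus blows up $P_1,\dots,P_k$.
\end{proof}

\subsection{The divisor attached to a ruling}
Every ruling $f$ is nef and satisfies $f^2=0$ and $K\cdot f=-2$. Below, moduli spaces for different chambers are always identified along the open set of bundles that they have in common.

\begin{lemma}\label{divisor}
For each ruling $f$ of $S$ there is a chamber whose moduli space $M_f$ has the following properties.
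\begin{enumerate}
\item $M_f$ is isomorphic to $X$ in codimension one.
\item The locus $E_f=\{F\in M_f:\Hom(F,\cO(f))\neq0\}$ is $\PP\Ext^1(\cO(f),\cO(-K-f))\cong\PP^{n-1}$, and its normal bundle is $\cO(-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=(k-6)h-K$ be the class of Lemma~\ref{XisM}. Consider an effective class $D$ with $D\cdot(D+K)=-2$ and $D^2\in\{0,1\}$. It satisfies $D\cdot h\geq1$, so
$$(2D+K)\cdot L\geq2(k-4)+9-2k=1.$$
If $D\neq f$, the Hodge index theorem gives $D\cdot f\geq1$, that is, $(2D+K)\cdot f\geq0$. On the other hand, $(2f+K)\cdot f=-2$.

Any class $D$ with $D^2\in\{0,1\}$ that defines a wall is effective. Indeed, $\chi(D)=D^2+2>0$, and $h^2(D)=0$ because $(K-D)\cdot A=\frac32K\cdot A<0$ for $A\in\cU$ on the wall. Hence the ray $L+tf$, $t\geq0$, which lies in $\cU$, crosses the wall $(2f+K)^\perp$ and meets no other wall with $D^2\in\{0,1\}$.

Take a long segment of this ray and perturb it slightly, so that it crosses one wall at a time. Let $M_f$ be the moduli space just before the wall $(2f+K)^\perp$. Then (1) holds. A bundle with a nonzero map to $\cO(f)$ is unstable on the other side of this wall, so (2) follows from Theorem~\ref{walls}(3).
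\end{proof}

We also write $E_f$ for the corresponding prime divisor on $X$.

\begin{lemma}\label{distinct}
Distinct rulings $f$ and $g$ give distinct divisors $E_f$ and $E_g$ on $X$.
\end{lemma}

\begin{proof}
Let $\cF$ be a universal family on $S\times M_f$, and let $p$ be the projection to $M_f$. For $F\in M_f$ we have $H^2(F^\vee(g))=\Hom(\cO(g-K),F)^\vee=0$ by stability. Computing on a bundle in $E_f$, we find
$$\chi(F^\vee(g))=\chi(g-f)+\chi(K+f+g)=(1-f\cdot g)+(f\cdot g-1)=0.$$
So $Rp_*(\cF^\vee(g))$ is represented by a map between two vector bundles of the same rank. Its determinant is a section $\theta$ of $\lambda=\det Rp_*(\cF^\vee(g))^{-1}$, which vanishes exactly where $\Hom(F,\cO(g))\neq0$. By Lemma~\ref{divisor}, applied to both $f$ and $g$, the divisor of $\theta$ is a positive multiple of the strict transform of $E_g$.

Let $\ell$ be a line in $E_f\subset M_f$. Up to a twist by a line bundle on $\ell$, which does not affect $\lambda$, there is an exact sequence
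$$0\to\cO(-K-f)\boxtimes\cO_\ell(1)\to\cF|_{S\times\ell}\to\cO(f)\boxtimes\cO_\ell\to0.$$
Therefore $\lambda\cdot\ell=\chi(K+f+g)=f\cdot g-1\geq0$. Since $E_f\cdot\ell=-1$, we have $E_g\neq E_f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rulings}]
Choose finitely many prime divisors whose classes generate $\Eff(X)=\Eff(M_f)$. On $M_f$, the divisor $E_f$ is the only prime divisor of negative degree on the lines of $E_f$. So it must be one of the chosen generators. We conclude by Lemma~\ref{distinct}.
\end{proof}

\section{Blowups of the plane with finitely many rulings}\label{sec:plane}

Call a smooth projective rational surface \emph{tame} if it has finitely many rulings. This section is devoted to the following statement.

\begin{proposition}\label{plane}
There is an integer $k_1$ with the following property. If $Z\subset\PP^2$ is a set of at least $k_1$ points, no three collinear, whose blowup is tame, then all but at most one of the points of $Z$ lie on a conic.
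\end{proposition}

We will use three simple observations. If $T\to T'$ is a birational morphism of smooth surfaces and $T$ is tame, then so is $T'$. A surface with polyhedral effective cone is tame, because each ruling spans an extremal ray of the nef cone. Finally, a tame surface of Picard number at least $3$ has finitely many $(-1)$-curves, because each of them lies in a singular fiber of some ruling, as one sees by contracting it.

\subsection{Anticanonical surfaces}
The first lemma is well known; compare \cite{Tot08} and \cite{AL11}. We include a proof.

\begin{lemma}\label{nine}
Let $T$ be a tame surface whose canonical class $K$ satisfies $K^2=0$, with $-K$ nef. Then the $(-2)$-curves of $T$ span $K^\perp\otimes\QQ$.
\end{lemma}

\begin{proof}
Suppose that they span a proper subspace $V$. We claim that some $v\in K^\perp\setminus\QQ K$ is nonnegative on all $(-2)$-curves. If $V+\QQ K\neq K^\perp\otimes\QQ$, take $v$ orthogonal to $V$. Otherwise $V$ is negative definite, so the $(-2)$-curves are linearly independent, and we may take $v\in V$ positive on all of them.

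Fix a $(-1)$-curve $E$. For $m\geq0$, put
$$E_m=E+mv+\big(mE\cdot v+\tfrac12m^2v^2\big)K.$$
These are distinct integral classes with $E_m^2=K\cdot E_m=-1$, and they are effective by Riemann--Roch. Hence $E_m\cdot C<0$ for some curve $C$ with $C^2<0$. It is not a $(-2)$-curve, so it is a $(-1)$-curve. Then $E_m-C\in K^\perp$ has nonnegative square, so it is a multiple of $K$, and $E_m^2=C^2$ forces $E_m=C$. Thus $T$ has infinitely many $(-1)$-curves, a contradiction.
\end{proof}

Next we pass to $K^2=-1$. As in \cite{Har85} and \cite{CD12}, we restrict line bundles to an anticanonical curve.

\begin{lemma}\label{ten}
Let $T$ be a tame surface with $K^2=-1$, and let $D\in|-K|$ be an integral curve. Then the image of the restriction map $\tau\colon K^\perp\to\Pic^0(D)$ is killed by $16!$.
\end{lemma}

\begin{proof}
Put $\Lambda=K^\perp$. Let $m$ be a power of a prime $p$, and let $\chi\colon\Lambda\to\ZZ/m$ be a surjection that factors through $\tau(\Lambda)$. It suffices to show that $m\leq16$.

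We first find a primitive isotropic vector $\delta\in\Lambda$ such that
\begin{equation}\label{delta}
\chi(\delta)=0\quad\text{and}\quad\chi(\delta^\perp)=\ZZ/m,
\end{equation}
where $\delta^\perp$ is taken in $\Lambda$. The lattice $\Lambda$ is even and unimodular of signature $(1,9)$. So $\Lambda=\langle u,u'\rangle\oplus N$, where $u^2=u'^2=0$, $u\cdot u'=1$, and $N$ is the negative definite $E_8$ lattice. For $x\in N$, set $q(x)=-x^2/2$ and $\delta_x=u+q(x)u'+x$. The vector $\delta_x$ is primitive and isotropic, and it is orthogonal to $y-(x\cdot y)u'$ for all $y\in N$. The polynomial
$$\phi(x)=\chi(\delta_x)=\chi(u)+q(x)\chi(u')+\chi(x)$$
has differential $y\mapsto\chi(y-(x\cdot y)u')$. By Hensel's lemma, we only need a nonsingular zero of $\phi$ modulo $p$.

After possibly exchanging $u$ and $u'$, either $\chi(u')$ is a unit, or $\phi$ is a nonconstant affine function modulo $p$. The second case is clear. In the first, $\phi=aq(x-x_0)+b$ with $a$ a unit. A nonsingular zero exists because $q$, being nondegenerate of rank $8$ modulo $p$, takes every value on a nonzero vector.

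Changing sign, we may assume that $\delta$ has positive degree on an ample class. Reflections in $(-2)$-curves preserve $\tau$, since these curves are disjoint from $D$, so they preserve \eqref{delta}. Reflecting in a $(-2)$-curve on which $\delta$ is negative lowers the degree of $\delta$. We may therefore assume that $\delta$ is nonnegative on all $(-2)$-curves.

The class $\delta+K$ has square $-1$ and is effective by Riemann--Roch, so it is negative on some curve $E$ with $E^2<0$. This curve is neither $D$ nor a $(-2)$-curve. Hence it is a $(-1)$-curve, and $\delta\cdot E\leq0$. The effective class $E-K$ has square zero and $\delta\cdot(E-K)\leq0$, so it is proportional to $\delta$ by the Hodge index theorem.

Let $T'$ be the surface obtained by contracting $E$. Then $\delta^\perp=K_{T'}^\perp$, and the image of $D$ is an integral anticanonical curve of square zero. By Lemma~\ref{nine}, the $(-2)$-curves of $T'$ span $\delta^\perp\otimes\QQ$, and they lie in the kernel of $\chi$. So the kernel of the surjection $\delta^\perp/\ZZ\delta\to\ZZ/m$ contains eight independent vectors of square $-2$. Since $\delta^\perp/\ZZ\delta$ is definite and unimodular of rank $8$, Hadamard's inequality gives $m\leq(\sqrt2)^8=16$.
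\end{proof}

\begin{corollary}\label{oncubic}
Let $T_0$ be $\PP^2$ or $\PP^1\times\PP^1$, let $D\subset T_0$ be an integral anticanonical curve, and let $Z_0$ be a finite set of smooth points of $D$. If the blowup of $T_0$ at $Z_0$ is tame, then $|Z_0|\leq c:=(16!)^2$.
\end{corollary}

\begin{proof}
We may assume that $|Z_0|\geq10$. Lemma~\ref{ten}, applied to the subsets of $K_{T_0}^2+1$ points, shows that $\cO_D(Q-Q')$ is killed by $16!$ for all $Q,Q'\in Z_0$. For fixed $Q'$ these line bundles are distinct, and $\Pic^0(D)$ is an elliptic curve, $\mathbb G_m$ or $\mathbb G_a$.
\end{proof}

\subsection{Torsion conditions on eleven points}
We need the following case of the relative Manin--Mumford theorem. For products of elliptic curves, see also \cite{Kuh21}.

\begin{theorem}[{\cite[Theorem 1.1]{GH23}}]\label{RMM}
Let $Y$ be a smooth irreducible quasi-projective variety, $\mathcal J\to Y$ an abelian scheme of relative dimension $g$, and $\sigma$ a section whose multiples have Zariski dense union in $\mathcal J$. If $\sigma(y)$ is torsion for a Zariski dense set of $y\in Y$, then $\dim Y\geq g$.
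\end{theorem}

Let $U\subset(\PP^2)^{11}$ be the open set of tuples of distinct points such that any nine of them lie on a unique cubic, and this cubic is smooth. Each of the $55$ subsets $I\subset\{1,\dots,11\}$ with nine elements gives a family of cubics over $U$. Let $\mathcal J_I$ be its Jacobian and $j_I$ its $j$-invariant, and let $\sigma_I$ be the section of $\mathcal J_I$ given by the difference of the first two points indexed by $I$. Let $\Sigma\subset U$ be the set where all the $\sigma_I$ are torsion, and put
$$W=\overline\Sigma\cup\big((\PP^2)^{11}\setminus U\big).$$

\begin{lemma}\label{quartic}
If $B\subset\PP^2$ is an irreducible curve of degree at least $4$, then $B^{11}\not\subset W$.
\end{lemma}

\begin{proof}
Since $B$ lies on no cubic, nine general points of $B$ determine a cubic. The resulting map $B^9\dashrightarrow\PP^9$ has finite fibers, so it is dominant. Hence $B^{11}$ meets $U$, and each $j_I$ is nonconstant on $B^{11}\cap U$. By symmetry, $j_I$ depends on every one of the variables indexed by $I$, and on no others. It follows that $j_I$ and $j_J$ are algebraically independent on $B^{11}\cap U$ for $I\neq J$.

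In the same way, for general $Q_1,Q_2\in B$, seven more points of $B$ determine a general cubic through $Q_1$ and $Q_2$. Any two distinct points of any smooth cubic can be moved to $Q_1$ and $Q_2$ by a projectivity. So $\sigma_I$ is not a torsion section over $B^{11}\cap U$.

Suppose that $B^{11}\subset W$. Then $B^{11}$ lies in an irreducible component $Y$ of $\overline\Sigma$, and the two properties above hold over $Y\cap U$ as well. The geometric generic fibers of the $\mathcal J_I$ over $Y$ are thus pairwise non-isogenous, and the $\sigma_I$ have infinite order. Hence the multiples of $(\sigma_I)_I$ are dense in the fiber product of the $\mathcal J_I$. Theorem~\ref{RMM}, applied over the smooth locus of $Y\cap U$, gives $22\geq\dim Y\geq55$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{plane}]
Choose $d$ such that $W$ is cut out by forms of multidegree $(d,\dots,d)$, and put $k_1=d^2+d(c+1)+1$. If nine points of $Z$ lie on a smooth cubic, their differences are torsion by Lemma~\ref{nine}, because the $(-2)$-curves are disjoint from the cubic. Hence $Z^{11}\subset W$.

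Let $\widehat Z$ be the common zero locus of the forms of degree $d$ that vanish on $Z$. Arguing one variable at a time, we get $\widehat Z^{11}\subset W$. By Lemma~\ref{quartic}, $\widehat Z$ contains no irreducible curve of degree at least $4$. So it consists of at most $d$ irreducible curves of degree at most $3$ and at most $d^2$ further points. One of these curves, say $C$, contains at least $c+2$ points of $Z$. It is not a line, and by Corollary~\ref{oncubic} it is not a cubic. Thus $C$ is a conic.

Suppose that two points of $Z$ lie off $C$. Blow them up and contract the line joining them, which contains no other point of $Z$. We obtain $\PP^1\times\PP^1$. The conic $C$ becomes an integral anticanonical curve, smooth at the points of $Z\cap C$. This contradicts Corollary~\ref{oncubic}.
\end{proof}

\section{Configurations on a cone over a rational normal curve}\label{sec:cone}

In this section we prove Theorem~\ref{family}, by constructing a log Fano structure when $n$ is odd. The boundary is built from Hankel determinants, which also provide the generators of the Cox ring in \cite{CT06}.

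Write $P=(P_0,\dots,P_{n+3})$, where $P_0$ is the center of the projection. The Gale dual points $Q_1,\dots,Q_{n+3}$ lie on a conic. If $Q_0$ lies on it too, then $P$ lies on a rational normal curve and \cite[Theorem 1.2]{CT06} applies. So we assume that it does not. Adding a general point of the conic to $Q$ exhibits $P$ as a projection of a configuration of the same kind in $\PP^{n+1}$. By Lemma~\ref{minors}, we may therefore assume for the rest of the section that $n=2r+1$.

\subsection{Hankel determinants}
Choose coordinates $(z_0:\dots:z_{2r}:w)$ such that $P_0=(0:\dots:0:1)$ and $P$ lies on the cone $\mathcal S$ with vertex $P_0$ over the curve $(1:t:\dots:t^{2r})$. The transformations
$$(z,w)\mapsto(gz,\ aw+l(z)),\qquad g\in\mathrm{PGL}_2,\quad a\in\CC^*,\quad l\text{ a linear form},$$
where $\mathrm{PGL}_2$ acts through its irreducible representation of dimension $n$, preserve $\mathcal S$. They form a group $\cA=\CC^n\rtimes(\mathrm{PGL}_2\times\CC^*)$. Setting $z_{2r+1}=w$, we define
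\begin{align*}
\Theta&=\det(z_{i+j})_{0\leq i,j\leq r},&\Psi&=\det(z_{i+j+1})_{0\leq i,j\leq r},\\
\Theta'&=\det(z_{i+j})_{0\leq i,j<r},&\Psi'&=\det(z_{i+j+1})_{0\leq i,j<r}.
\end{align*}
We use the same letters for the corresponding hypersurfaces. The hypersurface $\Theta$ is $\cA$-invariant, and $\Psi-w\Psi'$ does not involve $w$.

Let $\Gamma\subset\mathcal S$ be the rational normal curve $(1:t:\dots:t^n)$, which passes through $P_0$ at $t=\infty$. The matrices defining $\Theta$ and $\Psi$ have rank at most one along $\Gamma$ and along the line of $\mathcal S$ over $t=0$. So both determinants have multiplicity at least $r$ along these two curves.

The initial terms in the next proof were used in \cite{CMSV18} to study Hankel determinantal rings.

\begin{lemma}\label{hankel}
\begin{enumerate}
\item The pairs $(\PP^n,\Theta+\Psi)$ and $(\PP^n,\Theta'+\Psi')$ are log canonical.
\item $\Theta'$ lies in the linear span of the $\mathrm{PGL}_2$-orbit of $\Psi'$.
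\end{enumerate}
\end{lemma}

\begin{proof}
Give $z_j$ the weight $j^2$. In each determinant, the diagonal term is the unique term of largest weight. So $\Theta\Psi$ and $\Theta'\Psi'$ degenerate to $z_0\cdots z_{2r+1}$ and $z_0\cdots z_{2r-1}$. Statement (1) follows from the semicontinuity of log canonical thresholds.

For (2), regard $z$ as a linear form on binary forms of degree $2r$. For a binary quadratic form $q$, let $A_q(z)$ be the discriminant of $p\mapsto z(qp^2)$, where $p$ has degree $r-1$. The map $q\mapsto A_q$ is equivariant, with $A_{xy}=\Psi'$ and $A_{y^2}=\Theta'$. The multiples of translates of $xy$ are dense among all $q$, and (2) follows.
\end{proof}

\subsection{Three rational normal curves}
For $j\geq1$, let $t_j\in\PP^1$ be the parameter of the line of $\mathcal S$ through $P_j$. By Proposition~\ref{gale}, we may regard $t_j$ also as the parameter of $Q_j$ on the conic. The lines through $Q_0$ define an involution of the conic, and we choose the coordinate so that it is $t\mapsto-t$. After renumbering, $t_1,t_2,t_3\in\CC^*$. Since no three points of $Q$ are collinear, $t_i\neq\pm t_j$ for $i\neq j$.

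For $i=1,2,3$, let $\Gamma_i$ be the rational normal curve through the $n+3$ points of $P\setminus\{P_i\}$. Its projection from $P_0$ is a rational normal curve sharing $n+2$ points with the base of $\mathcal S$. So $\Gamma_i\subset\mathcal S$, and $t$ is a coordinate on $\Gamma_i$. The Gale dual of $P\setminus\{P_i\}$ is the projection of $Q$ from $Q_i$. Hence $\Gamma_i$ passes through $P_0$ at $t=-t_i$.

A rational normal curve in $\mathcal S$ that passes through $P_0$ at $t=\infty$ is given by $w=p(t)$ with $\deg p=n$. It follows that there is $\varphi_i\in\cA$ with $\varphi_i(\Gamma)=\Gamma_i$ which acts on the base by $\infty\mapsto-t_i$ and $0\mapsto t_i$. Put $\Psi_i=\varphi_i(\Psi)$. Then
\begin{equation}\label{mult}
\Theta,\Psi_1,\Psi_2,\Psi_3\ \text{ have degree $r+1$ and multiplicity at least $r$ at every point of $P$.}
\end{equation}
The torus $T\subset\cA$ acting by $z_j\mapsto\mu^{j-r}z_j$, $0\leq j\leq n$, preserves $\Theta$ and $\Psi$. So $T_i=\varphi_iT\varphi_i^{-1}$ preserves $\Theta$ and $\Psi_i$.

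\begin{lemma}\label{generate}
The tori $T_1,T_2,T_3$ generate $\cA$.
\end{lemma}

\begin{proof}
They generate a closed connected subgroup $\cG$. In $\mathfrak{sl}_2\oplus\CC$, the image of the Lie algebra of $T_i$ is spanned by
$$\Big(\frac{t^2-t_i^2}{2t_i}\,\partial_t,\ r+1\Big).$$
The first components generate $\mathfrak{sl}_2$, which is perfect, and the second is nonzero. Hence $\cG$ maps onto $\mathrm{PGL}_2\times\CC^*$. The kernel is a subrepresentation of the irreducible representation $\CC^n$, so it suffices to show that it is not zero.

If it is zero, then $\cG$ is reductive, and it preserves a hyperplane not containing $P_0$. The only such hyperplane preserved by $T$ is $w=0$, which meets $\Gamma$ only at $t=0$. So the $\cG$-invariant hyperplane $w'=0$ meets $\Gamma_i$ only at $t=t_i$. On $\Gamma_i$ we then have
$$\frac{w'}{z_0}=c_i\,\frac{(t-t_i)^n}{t+t_i},\qquad c_i\neq0.$$
Let $w_j$ be the value of $w'/z_0$ at $P_j$. For distinct $i,j\in\{1,2,3\}$ we have $P_j\in\Gamma_i$, so
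$$c_jw_j=c_ic_j\,\frac{(t_j-t_i)^n}{t_j+t_i}=-c_iw_i,$$
because $n$ is odd. But three nonzero numbers cannot be pairwise opposite.
\end{proof}

\subsection{A log Fano structure}
For a divisorial valuation $\nu$ over $\PP^n$, we write $A(\nu)$ for its log discrepancy. For a form $F$, we write $\nu(F)$ for the value of $\nu$ on a local equation of $F$.

\begin{lemma}\label{klt}
For every $\nu$, one of $\nu(\Theta),\nu(\Psi_1),\nu(\Psi_2),\nu(\Psi_3)$ is smaller than $A(\nu)/2$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{hankel}(1), $\nu$ is then a log canonical place of each pair $(\PP^n,\Theta+\Psi_i)$. A connected group acting on a log canonical pair fixes its log canonical places, since these are monomial valuations on an equivariant log resolution. By Lemma~\ref{generate}, $\nu$ is $\cA$-invariant.

In each degree, the forms $F$ with $\nu(F)\geq A(\nu)/2$ thus make up an $\cA$-invariant vector space. In degree $r+1$, this space contains $\Psi$. Applying the substitutions $w\mapsto aw+l(z)$, we see that it contains the product of $\Psi'$ with any linear form. Choosing a linear form that does not vanish on the center of $\nu$, we get $\nu(\Psi')\geq A(\nu)/2$. By Lemma~\ref{hankel}(2), also $\nu(\Theta')\geq A(\nu)/2$. So $\nu$ is a log canonical place of $(\PP^n,\Theta'+\Psi')$.

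The forms $\Theta'$ and $\Psi'$ involve neither $z_{2r}$ nor $w$. Hence the center of $\nu$ is preserved by every linear transformation that changes only these two coordinates. In other words, it is a cone whose vertex contains the line $z_0=\dots=z_{2r-1}=0$. The vertex is an $\cA$-invariant linear space, and the only nonempty ones are $\{P_0\}$ and $\PP^n$. So the center of $\nu$ is all of $\PP^n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{family}]
Put $X=X_P$. Let $\Delta$ be half the sum of four general members of the linear system spanned by $\Theta,\Psi_1,\Psi_2,\Psi_3$. By Lemma~\ref{klt} and Bertini's theorem, $(\PP^n,\Delta)$ is klt. By \eqref{mult}, $\Delta$ has degree $n+1$ and multiplicity at least $n-1$ at each point of $P$. Its crepant pullback $\Delta_X$ is therefore effective, $(X,\Delta_X)$ is klt, and $K_X+\Delta_X\sim_\QQ0$.

We claim that $D=-\frac12K_X=(r+1)H-r\sum E_j$ is big. The cone $\Theta$ shows that $D-E_0$ is effective. For $j\geq1$, choose new coordinates in which $P_j=(0:\dots:0:1)$ and the rational normal curve through $P_1,\dots,P_{n+3}$ is $\Gamma$. The determinant $\Theta$ in these coordinates shows that $D+rE_0-E_j$ is effective. Hence $(r+1)D-E_j$ is effective for all $j\geq0$. Since $(r+1)H=D+r\sum E_j$, the class $mD-(r+1)H$ is effective for some $m>0$, and the claim follows.

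Write $-K_X\sim_\QQ B+B'$ with $B$ ample and $B'$ effective. For small $\varepsilon>0$, the pair $(X,(1-\varepsilon)\Delta_X+\varepsilon B')$ is klt and log Fano. So $X$ is a Mori dream space by \cite[Corollary 1.3.2]{BCHM10}.
\end{proof}

\section{The classification}\label{sec:proof}

In this section we assemble the proof of Theorem~\ref{main}. We first show that rational normal curves can be recognized from plane projections, even if each projection is allowed one stray point.

\begin{lemma}\label{recognize}
Let $Z$ be a configuration of at least $m+39$ points in $\PP^m$, $m\geq3$. Suppose that projection from any $m-2$ points of $Z$ maps all but at most one of the remaining points to a conic. Then $Z$ lies on a rational normal curve.
\end{lemma}

\begin{proof}
First let $m=3$. Each $p\in Z$ is the vertex of an irreducible quadric cone $C_p$ containing all but at most one point of $Z$. Two of these cones meet in a curve of degree at most $4$ through at least $40$ points of $Z$. Some irreducible component $B$ of this curve contains at least $10$ of them. It is not planar, so it has degree $3$ or $4$. By B\'ezout's theorem, $B\subset C_p$ for every $p\in Z$.

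Projection from $p$ thus maps $B$ onto a conic, so $\deg B-\operatorname{mult}_pB$ is even. Taking for $p$ a smooth point of $B$, we see that $\deg B=3$. The same parity condition then shows that every $p\in Z$ lies on $B$.

Now let $m\geq4$. By induction, the projection of $Z$ from any of its points lies on a rational normal curve. Let $B$ be the rational normal curve through $p_1,\dots,p_{m+3}\in Z$. A rational normal curve in $\PP^{m-1}$ is determined by $m+2$ of its points, so $Z$ lies on the cones over $B$ with vertices $p_1$ and $p_2$. If some $p\in Z$ were not on $B$, the distinct lines $pp_1$ and $pp_2$ would each be secant or tangent to $B$. They would span a plane meeting $B$ in a scheme of length at least $4$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication $(3)\Rightarrow(1)$ follows from \cite[Theorem 1.2]{CT06} and Theorem~\ref{family}, and $(1)\Rightarrow(2)$ is immediate.

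Put $k_0=2\max\{k_1,39\}$, with $k_1$ as in Proposition~\ref{plane}, and assume (2). Write $k=n+s+2$. Then $s\geq2$ and $\max\{n,s\}+2\geq\max\{k_1,39\}$.

Suppose first that $s\geq n$. Projecting $P$ from any $n-2$ of its points gives $s+4$ points in the plane. Their blowup has polyhedral effective cone by Lemma~\ref{minors}, so it is tame. By Proposition~\ref{plane} and Lemma~\ref{recognize}, $P$ lies on a rational normal curve.

Suppose now that $n>s$, and let $Q\subset\PP^s$ be the Gale dual of $P$. The projection of $Q$ from any $s-2$ of its points is Gale dual to a subset $P'\subset P$ of $n+4$ points. By Lemma~\ref{minors}, $\Eff(X_{P'})$ is polyhedral. By Theorem~\ref{rulings} and Proposition~\ref{plane}, all but at most one of the projected points lie on a conic. If $s=2$, this is condition (3). If $s\geq3$, then $Q$ lies on a rational normal curve by Lemma~\ref{recognize}, and so does $P$ by Proposition~\ref{gale}.
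\end{proof}

\begin{proof}[Proof of Corollary~\ref{hilbert}]
The condition on the Pl\"ucker coordinates says that the points $P_i\in\PP(\CC^k/G)$ are in linearly general position. The ring of invariants is $\Cox(X_P)$, with $n=k-g-1$. Moreover, $G$ is a generalized Reed--Solomon code exactly when the Gale dual points lie on a rational normal curve, and forgetting a coordinate deletes one of these points. The statement now follows from Theorem~\ref{main} and Proposition~\ref{gale}.
\end{proof}

\end{document}
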